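\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{thm}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}

\newcommand{\co}{\colon\thinspace}
\newcommand{\C}{\mathbb C}
\newcommand{\g}{\mathfrak g}
\newcommand{\m}{\mathfrak m}
\newcommand{\rr}{\mathfrak r}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\CS}{CS}

\begin{document}

\title{Good groups are amenable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the $\pi_1$-null disk lemma, the step in $4$-dimensional topological surgery that depends on the fundamental group, fails for every nonamenable group. The argument uses a random labeling of a graph of large girth to transplant disks from the given group to a free group, where they are excluded by a count of edges. In particular, there are torsion groups that are not good.
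\end{abstract}

\maketitle

\section{Introduction}

The surgery and s-cobordism theorems are available for topological $4$-manifolds whose fundamental group is \emph{good} (definition \ref{good}). Freedman proved that the trivial group is good \cite{F0}, and then that elementary amenable groups are good \cite{F1}. Groups of subexponential growth were added in \cite{FT, KQ}, and groups of finite collision rank in \cite{K}.

Freedman conjectured that nonabelian free groups are not good, and formulated the A-B slice problem \cite{F2} as a place to look for an obstruction. The homotopy and homotopy$^+$ solutions of Freedman and Krushkal \cite{FK1, FK2} showed that the natural candidates, Milnor's invariants with few repeated indices, do not provide one. An obstruction of a different kind appears in recent preprints of OpenAI \cite{O1, O2}. It shows that the free group of rank two is not good, and hence that no group containing it is good. Here we show that free subgroups are not needed:

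\begin{thm} \label{main} \sl
Every good group is amenable.
\end{thm}

The theorem is new for all nonamenable groups without nonabelian free subgroups. These include the free Burnside groups of rank at least two and odd exponent at least $665$ \cite{Ad}, Olshanskii's monsters \cite{Ol}, Monod's groups of piecewise projective homeomorphisms \cite{Mo}, and the finitely presented groups of \cite{OS, LM}. Thompson's group $F$ is also on this list, according to the preprint \cite{O4}.

The scope of the statement is as follows. It says that the $\pi_1$-null disk lemma fails for each of these groups. We do not construct a counterexample to surgery with a prescribed fundamental group, and we do not address the converse of theorem \ref{main}.

The obstruction of \cite{O1, O2} is found by cutting a $4$-manifold along $3$-manifolds dual to the generators of a free group. A group such as a Burnside group does not split, and no such cuts are available. The new ingredient of this paper is a way of moving the disks to another $4$-manifold where they are available. We label the edges of a finite $6$-regular graph $G$ by random elements of a nonamenable group $\Gamma$. Kesten's theorem implies that a path in $G$, read in $\Gamma$, rarely returns close to its starting point. This lets us reassemble disks that are $\pi_1$-null over $\Gamma$ into disks that are $\pi_1$-null over the free group $\pi_1 G$, after discarding a small fraction of the vertices. The construction was suggested by the theorem of Gaboriau and Lyons \cite{GL} that nonamenable groups contain free groups in a measurable sense, and by Thom's invariant forests of large degree \cite{Th}. Neither result is used.

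We have no control over $G$ beyond its average degree, so we need an obstruction which depends on nothing else. This is theorem \ref{count}, a version of the endpoint-assignment theorem of \cite{O3}. Its proof follows the strategy of \cite{O1, O2}. The triple commutators, the Chern--Simons potentials of the cuts, the identities (\ref{vertex identities}), the use of symbolic powers and of Artin approximation, and the truncated de Rham complex in characteristic $p$ all come from those papers. We give a complete proof of the version we need, so theorem \ref{main} does not depend on these preprints.

Sections \ref{background} and \ref{CS section} contain the geometric and the analytic preliminaries. Section \ref{example} treats the free group as an example. Theorem \ref{count} is proved in sections \ref{char p section} and \ref{count section}, and theorem \ref{main} in section \ref{proof section}, which may be read directly after section \ref{background}.

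\section{Good groups and the cutting problem} \label{background}

We refer to \cite[Chapter 2]{FQ} for capped gropes. As usual, caps may intersect one another but not the body, and a capped grope is identified with its untwisted $4$-dimensional thickening. The following definition is from \cite{FT}, in the form given in \cite[Definition 3.2]{PRT}.

\begin{definition} \label{good}
A group $\Gamma$ is \emph{good} if for every disk-like capped grope $G^c$ of height $3/2$ and every homomorphism $\phi\co \pi_1 G^c\to \Gamma$, the framed attaching circle bounds an immersed disk in $G^c$ whose double point loops lie in $\ker\phi$.
\end{definition}

Two operations will be used. \emph{Height raising} \cite[Proposition 2.7]{FQ} finds, inside a union-of-disks-like capped grope of height at least $3/2$, one of any given height with the same attaching region. \emph{Contraction} \cite[Section 2.3]{FQ} lowers the height by one. Surfaces meeting the old caps can then be \emph{pushed off}, at the cost of new intersections among those surfaces.

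\subsection{The handlebody of a graph}
Let $G$ be a finite connected graph. Each edge consists of two half-edges. Let $X(G)$ be the oriented $4$-dimensional handlebody with a $0$-handle for each vertex, a $1$-handle for each edge, and eighteen \emph{auxiliary} $1$-handles attached to each $0$-handle.

The handle of an edge $e$ contributes $S^2\times I$ to the boundary. View it as $S^3$ with an open ball removed from each side of a Heegaard torus $T_e$. The two sides are punctured solid tori $O_h$, one for each half $h$ of $e$. The tori $T_e$ cut $\partial X(G)$ into pieces $K_v$, indexed by the vertices. Each $K_v$ is a connected sum of solid tori, one for each half-edge at $v$, and of eighteen copies of $S^1\times S^2$. Fix a map $q\co X(G)\to G$, homotopic to the obvious collapse, which on the boundary crosses $e$ along a thin collar of $T_e$ and is constant on the rest of each $K_v$.

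Choose base points $o_v\in K_v$ and $o_e\in T_e$, and for each half-edge an arc from $o_v$ to $o_e$ through $O_h$. The group $\pi_1K_v$ is freely generated by the longitudes $z_h\subset T_e$ of the $O_h$, based by these arcs, together with loops
$$\ell^{\,\epsilon}_{j,i}, \qquad i,j\in\{1,2,3\},\quad \epsilon\in\{+,-\},$$
running over the auxiliary handles. If $h,h'$ are the halves of $e$, then $z_h, z_{h'}$ form a basis of $H_1(T_e)$, and $z_{h'}$ bounds a disk in $O_h$. In particular every $z_h$ is null-homotopic in $X(G)$.

Consider the grope of height $3/2$ whose two surfaces have genus one. The $3$-dimensional thickening $N$ of its body is a boundary connected sum of three solid tori, whose longitudes $m_1,m_2,m_3$ are the tips. The attaching curve represents a word $\omega(m_1,m_2,m_3)$ which is trivial when any $m_j$ is set to $1$, and which equals $[m_1,[m_2,m_3]]^{\pm1}$ modulo the fourth term of the lower central series. Here $[a,b]=aba^{-1}b^{-1}$. Given three distinct half-edges $h_1,h_2,h_3$ at $v$ and signs $\epsilon_1,\epsilon_2,\epsilon_3$, the corresponding \emph{test word} is
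\begin{equation} \label{test word}
\omega(\hat z_1,\hat z_2,\hat z_3)\in\pi_1K_v, \qquad
\hat z_j=\big[\big[[z_{h_j},\ell^{\,\epsilon_j}_{j,1}],\ell^{\,\epsilon_j}_{j,2}\big],\ell^{\,\epsilon_j}_{j,3}\big].
\end{equation}

\begin{lemma} \label{disks} \sl
Let $\phi\co\pi_1X(G)\to\Gamma$ be a homomorphism to a good group. Then the test words $r$ are represented by curves $\gamma_r$ in the pieces $K_v$ which bound pairwise disjoint properly immersed disks $\Delta_r\subset X(G)$, with all double point loops in $\ker\phi$. The curve $\gamma_r$ misses every $O_h$ other than the three that occur in $r$.
\end{lemma}

\begin{proof}
For each $r$ embed a copy $N_r$ of $N$ in the interior of $K_v$, as a neighborhood of a wedge of circles representing $\hat z_1,\hat z_2,\hat z_3$ and missing the other $O_h$. By general position the $N_r$ are disjoint. In a collar of the boundary, $N_r\times[0,1]$ is the thickened body of a grope, with attaching curve $\gamma_r$ in $N_r\times 0$ and tips in $N_r\times 1$. Since $\hat z_j$ is in the normal closure of $z_{h_j}$, the tips bound generically immersed disks in the complement of the collar. A full twist in the $j$th handle of $N_r$ changes the framing of the $j$th tip by one and does not change the link formed by the tips. So the embeddings can be chosen to make these disks framed caps.

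Raise the height of the resulting capped gropes to $5/2$. Contract the first one and push the caps of the others off it, then do the same with the second, and so on. A grope which has been contracted is disjoint from all the others and remains so. We end with pairwise disjoint capped gropes of height $3/2$, and definition \ref{good} applies to each of them.
\end{proof}

\subsection{Cuts}
Suppose now that $G$ has no loops. Multiple edges are allowed. A \emph{cut} of $X(G)$ is a family of disjoint, connected, oriented, smoothly and properly embedded compact $3$-manifolds $Y_e$ with $\partial Y_e=T_e$.

A cut divides $X(G)$ into connected pieces $W_v$ with $W_v\cap\partial X(G)=K_v$. To see this, let $G^*$ be the graph dual to the cut. The map $G\to G^*$ is bijective on edges and onto on vertices. It is also onto on $H_1$, because $H_1(\partial X(G))\to H_1(X(G))\to H_1(G^*)$ is onto and factors through $H_1(G)$. Comparing Euler characteristics, $G=G^*$.

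Call a cut \emph{admissible} if, for every $v$, all test words at $v$ are trivial in $\pi_1W_v$. Call a compact subset of $X(G)$ \emph{null} if $q$ is null-homotopic on a neighborhood of it.

\begin{lemma} \label{null implies cut} \sl
Suppose that the test words are represented by curves in the $K_v$ bounding pairwise disjoint, null, properly immersed disks. Then $X(G)$ has an admissible cut.
\end{lemma}

\begin{proof}
We may assume that the curves miss the collars of the tori. Near each disk $q$ lifts to the universal cover of $G$, and near the boundary curve the lift takes $\partial X(G)$ to a single vertex. Contract the lift to this vertex along geodesics, using a cutoff function. This is a homotopy rel $\partial X(G)$ to a map which sends each disk to a vertex. Make the new map transverse to the midpoints of the edges, and let $Y_e$ be the component of the preimage that contains $T_e$. The disks miss the $Y_e$, so a disk with boundary in $K_v$ lies in $W_v$.
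\end{proof}

\begin{thm} \label{count} \sl
Let $G$ be a finite connected graph without loops. If $X(G)$ has an admissible cut, then each edge can be assigned to one of its endpoints so that no vertex receives more than two edges. In particular $|E(G)|\leq 2|V(G)|$.
\end{thm}

\section{Representations and the Chern--Simons potential} \label{CS section}

In this section and in section \ref{count section}, homology and cohomology have complex coefficients. Let $\g$ be the algebra of complex $2\times2$ matrices, with matrix units $E_{ij}$. The maximal ideal of the local ring under discussion is denoted by $\m$.

\subsection{Formal connections}
Let $R$ be a quotient of a power series ring over $\C$, and $M$ a compact connected manifold. A \emph{connection over $R$} is a $\g$-valued $1$-form $A$ on $M$ with coefficients in $\m$, that is, a compatible family of elements of $\Omega^1(M)\otimes\g\otimes\m/\m^n$. Its curvature is $F=dA+A\wedge A$.

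A flat connection has the form $g^{-1}dg$ for a unique based map $g$ from the universal cover to $1+\g\otimes\m$. This map is equivariant for a representation $\pi_1M\to1+\g\otimes\m$, the holonomy (compare \cite{GM}). Since $1+\g\otimes\m$ is an affine space, equivariant maps can be patched with a partition of unity. Hence every representation is a holonomy, and a flat connection with the correct holonomy near a connected boundary extends over $M$. Flat connections with conjugate holonomies are gauge equivalent.

Let $R(M)$ be the completed local ring of the scheme ${\rm Hom}(\pi_1M,GL_2)$ at the trivial representation. It carries a universal representation $\rho$, and its tangent space is $H^1(M;\g)$. Choose loops forming a basis of $H_1(M)$, and for each of them take the entries of either $\rho-1$ or $\log\rho$ as variables $\xi$. This gives a presentation $R(M)=\C[[\xi]]/J$ with $J\subset\m^2$. A connection over $\C[[\xi]]$ is \emph{universal} if its reduction modulo $J$ is flat with holonomy $\rho$. Its curvature then has coefficients in $J$.

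\begin{lemma} \label{curvature} \sl
Let $A$ be universal and let $\lambda$ be a nonzero linear functional on $J/\m J$. Then the $2$-form $\lambda(F)$ is closed and not exact.
\end{lemma}

\begin{proof}
It is closed since $dF=[F,A]$ has coefficients in $\m J$. Suppose $\lambda(F)=d\eta$. Choose $j\in J$ with $\lambda(j)=1$, and let $J'\subset J$ be the ideal $\ker\lambda$. Then $A-j\eta$ is flat modulo $J'$. Its holonomy defines a section of the projection $\C[[\xi]]/J'\to\C[[\xi]]/J$. Since $J\subset\m^2$, a section is onto. So $J'=J$, a contradiction.
\end{proof}

On a compact oriented $3$-manifold $M$ consider the functional of \cite{CS},
$$\CS(A)=\int_M\tr\big(\tfrac12A\wedge dA+\tfrac13A\wedge A\wedge A\big).$$
By Stokes' theorem, its variation and its value on the boundary of a $4$-manifold $W$ are
\begin{equation} \label{variation}
\delta\CS=\int_M\tr(\delta A\wedge F)-\tfrac12\int_{\partial M}\tr(A\wedge\delta A),
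\qquad \CS(A|_{\partial W})=\tfrac12\int_W\tr(F\wedge F).
\end{equation}
If $M$ is closed, $\CS$ is gauge invariant, and $\CS(A+\eta)-\CS(A)\in J^2$ whenever $F$ and $\eta$ have coefficients in $J$. So for closed $M$ the values of $\CS$ on any two universal connections agree modulo $J^2$.

\subsection{Two facts about power series}

\begin{lemma} \label{correction} \sl
Let $\Psi\in R[[y]]$ and let $f$ be a tuple of elements of $\m\subset R$. Suppose that the first and second partial derivatives of $\Psi$ at $f$ lie in $\m$, and let $\rr$ be the ideal generated by the first ones. For any $g\in\rr^2$ there is $f'\equiv f$ modulo $\rr$ with $\Psi(f')=\Psi(f)+g$. The first partial derivatives of $\Psi$ at $f'$ also generate $\rr$.
\end{lemma}

\begin{proof}
Let $n$ be the gradient at $f$. Write $g=n^TBn$ and $\Psi(f+\eta)=\Psi(f)+n^T\eta+\eta^TH(\eta)\eta$, where the matrix $H$ has entries in $\m+(\eta)$. The map $L\mapsto B-L^TH(Ln)L$ is an $\m$-adic contraction. If $L$ is its fixed point, take $f'=f+Ln$. The gradient changes by elements of $\m\rr$, so the last claim follows from Nakayama's lemma.
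\end{proof}

Let $\cA\subset\C[[y]]$ be the ring of \emph{algebraic} power series, the henselization of the polynomial ring at the origin. It is closed under differentiation. We use three known results.
\begin{itemize}
\item (Eisenstein) The coefficients of an algebraic series lie in a finitely generated subring of $\C$.
\item (Artin \cite[Theorem 1.10]{Ar}) If a finite system $\Phi(x,f)=0$ with algebraic $\Phi$ has a formal solution $f(x)$ with $f(0)=0$, then it has an algebraic solution agreeing with $f$ to any given order.
\item (Ein--Lazarsfeld--Smith \cite[Theorem A]{ELS}) On a smooth complex variety of dimension $k$, a function vanishing to order at least $kn$ along a reduced subscheme lies in the $n$th power of its ideal.
\end{itemize}
Artin's theorem is usually stated for polynomial $\Phi$. The case above follows because an algebraic series is a component of the solution of an \'etale polynomial system.

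\begin{lemma} \label{algebraic} \sl
Let $I\subset\cA$ be a proper ideal and $J=I\,\C[[y]]$. Suppose that $P(0)=0$ and that each $\partial P/\partial y_i$ lies in $J$ and in $\cA+J^n$ for every $n$. Then $P\in\cA+J^2$.
\end{lemma}

\begin{proof}
Let $\mathfrak a=\sqrt I$, so that $\mathfrak a\,\C[[y]]=\sqrt J$. The Taylor expansion $f\mapsto f(y+\eta)$ is a ring homomorphism
$$\theta\co\cA\to(\cA/\mathfrak a)[\eta]/(\eta)^n,$$
and makes the target a finite $\cA$-module. By \cite{ELS}, $\ker\theta\subset I^2$ if $n$ is large. The completion $\hat\theta$ of $\theta$ is given by the same formula.

A series without constant term lies in the radical of its gradient ideal, so $P\in\sqrt J$. Every derivative of $P$ of positive order lies in $\cA+J$. Thus $\hat\theta(P)$ lies in the uncompleted target. Completion is exact and faithful on finite modules, so $\hat\theta(P)=\theta(P')$ for some $P'\in\cA$, and $P-P'\in(\ker\theta)\,\C[[y]]\subset J^2$.
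\end{proof}

\subsection{The potential of a 3-manifold with torus boundary} \label{edge section}
Let $Y$ be a compact connected oriented $3$-manifold with boundary a torus $T$. Let $\alpha,\beta$ be a basis of curves on $T$, with dual closed forms $ds,dr$ satisfying $\int_Tds\wedge dr=1$. Suppose that $\beta=0$ in $H_1(Y)$, so that $\alpha\neq0$. Complete $\alpha$ to a basis $\alpha,g_1,\ldots,g_k$ of $H_1(Y)$ and write
$$R(Y)=\C[[a,y]]/J,$$
where $a=\log\rho(\alpha)$ and $y$ consists of the entries of the $\rho(g_i)-1$. Let $b$ be a lift of $\log\rho(\beta)$ to $\C[[a,y]]$. Its entries are in $\m^2$. Choose a universal connection $A$ equal to $a\,ds+b\,dr$ near $T$, and set
$$P(a,y)=\CS(A)+\tfrac12\tr(ab).$$
By (\ref{variation}),
\begin{equation} \label{dP}
\delta P=\int_Y\tr(\delta A\wedge F)+\tr(b\,\delta a).
\end{equation}
In particular $P\in\m^3$. Let $J_0\subset\C[[y]]$ be the image of $J$ under $a=0$. Let $\mathfrak b\supset J_0$ be the ideal whose image in $\C[[y]]/J_0$ is generated by the entries of $\rho(\beta)-1$.

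\begin{proposition} \label{edge} \sl
{\rm(1)} The partial derivatives of $P$ with respect to $y$ generate $J$.

{\rm(2)} Over $\C[t]/(t^2)$ there is a change of variables $y\mapsto y'$, with $y'\equiv y$ modulo $(t)+J_0$, such that
$$P(tE_{12},y)=P_Y(y')+t\,Q_Y(y')+t\,U(y').$$
Here $P_Y\in\m^3$ and $Q_Y$ are algebraic series, $Q_Y\equiv\rho(\beta)_{21}$ modulo $J_0$, and $U\in\mathfrak b^2$.
\end{proposition}

\begin{proof}
(1) By (\ref{dP}) these derivatives lie in $J$. The forms $\partial A/\partial y_i$, evaluated at the origin, are closed and vanish near $T$. Their periods show that they are a basis of $H^1(Y,T;\g)$. If a functional $\lambda$ on $J/\m J$ kills all $\partial P/\partial y_i$, then by (\ref{dP}) the class of $\lambda(F)$ pairs trivially with this basis. It vanishes by Lefschetz duality, so $\lambda=0$ by lemma \ref{curvature}. Now apply Nakayama's lemma.

(2) Write $P(tE_{12},y)=P_0(y)+tP_1(y)$. We first show that $P_0\in\cA+J_0^2$. Let $Y_0$ be the Dehn filling of $Y$ that kills $\alpha$, so that $R(Y_0)=\C[[y]]/J_0$. When $a=0$, $A$ extends over the filling as $b\,dr$, and $P_0$ is the value of $\CS$ on this universal connection. Modulo $J_0^2$ we may replace it by any other universal connection on $Y_0$.

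The functions $y$ define a morphism from ${\rm Hom}(\pi_1Y_0,GL_2)$ to affine space which is unramified at the trivial representation. Hence $J_0$ is generated by an ideal $I\subset\cA$, and $\rho$ is defined over $\cA/I$. Take a finite good cover of $Y_0$, constant transition matrices $g_{ij}\in 1+\g\otimes\m$ over $\cA/I$ for the flat bundle of $\rho$, and subordinate functions with $\sum\varphi_i^2=1$. The block matrix $(\varphi_i\varphi_jg_{ij})$ is an idempotent. Its image is the flat bundle, and since $\sum\varphi_i\,d\varphi_i=0$, the flat connection is $d$ followed by this idempotent.

Lift this matrix to $C^\infty(Y_0)\otimes\cA$ and iterate $\Pi\mapsto3\Pi^2-2\Pi^3$. The limit is an idempotent $\Pi$ over $\C[[y]]$ which, modulo any power of $J_0$, has entries in the algebraic tensor product $C^\infty(Y_0)\otimes\cA$. Applying $\Pi$ to the two columns of the block vector $(\varphi_i\cdot 1)$ gives a frame of its image. In this frame $\Pi\,d=d+A'$, and $A'$ is universal after conjugation by a constant. Writing $\partial_i=\partial/\partial y_i$, we also have $\Pi\,\partial_i=\partial_i+\xi_i$ for some $\xi_i$. The commutator of these two operators is
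$$\partial_iA'-d_{A'}\xi_i=\Pi\,[\partial_i\Pi,d\Pi]\,\Pi.$$
By the Bianchi identity $\int\tr(d_{A'}\xi_i\wedge F')=0$, so
$$\partial_i\CS(A')=\int_{Y_0}\tr\big(\Pi\,[\partial_i\Pi,d\Pi]\wedge\Pi\,d\Pi\wedge d\Pi\big)\in\cA+J_0^n$$
for every $n$. These derivatives lie in $J_0$ by (\ref{variation}). Lemma \ref{algebraic} now gives an algebraic $P_Y\equiv P_0$ modulo $J_0^2$.

By (1) and lemma \ref{correction}, $P_0(y)=P_Y(y_1)$ for new variables $y_1\equiv y$ modulo $J_0$, and the gradient of $P_Y$ generates $J_0$. By (\ref{dP}), $P_1\equiv(\log\rho(\beta))_{21}$ modulo $J_0$. Let $Q_Y\in\cA$ be a lift of $\rho(\beta)_{21}$. Expanding the logarithm,
$$P_1(y)=Q_Y(y_1)+U(y_1)+\sum_i n_i(y_1)\,\partial_iP_Y(y_1)$$
for some series $n_i$ and some $U\in\mathfrak b^2$. Take $y'=y_1+t\,n(y_1)$.
\end{proof}

\section{A motivating example} \label{example}

We pause to explain the constant in theorem \ref{count}, and to deduce theorem \ref{main} in the case of a free group.

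The converse of theorem \ref{count} is elementary. Suppose that the edges are assigned to endpoints, at most two to each vertex. Let $h$ be the half of $e$ at the endpoint that receives it, and let $h'$ be the other half. The union of $O_h$ with the adjacent attaching ball of the $1$-handle is a solid torus. Push its interior into the handle and call the result $Y_e$. The curve $z_{h'}$ bounds a disk in $Y_e$. So in each $\pi_1W_v$ all but at most two of the generators $z_h$ die, and with them all the test words. Theorem \ref{count} says that arbitrary cuts do no better than these.

Now suppose that the free group of rank three were good. Let $\cR$ be the rose with three petals, and apply lemma \ref{disks} to $q_*\co\pi_1X(\cR)\to\pi_1\cR$. The resulting disks are null. They lift to disjoint null disks in $X(G)$, where $G$ is the double cover of $\cR$ with two vertices joined by six edges. Lemma \ref{null implies cut} and theorem \ref{count} give $6\leq4$, a contradiction.

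For a general group $\Gamma$ the disks of lemma \ref{disks} lift only to the handlebody of a Cayley graph, and they run around its cycles. One would like to keep the disks based at the vertices of a subtree, and to retract the Cayley graph onto that subtree. If $\Gamma$ has no free subgroups, a tree of large degree cannot be chosen periodically, and there is no finite graph in which to count edges. The randomly labeled graph of section \ref{proof section} takes the place of the missing quotient.

\section{A lemma in characteristic $p$} \label{char p section}

Let $G$ be a finite graph without loops. Suppose that one half of each edge is called positive and the other negative. Given a field $\Bbbk$, let
$$\Lambda_v=\Bbbk[t_h,\tau_\ell]/(t_h^2,\tau_\ell^2),$$
with one variable $t_h$ for each positive half-edge at $v$ and one variable $\tau_\ell$ for each auxiliary loop. In a formula indexed by half-edges $h$, the letter $e$ denotes the edge containing $h$.

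\begin{definition} \label{system}
A \emph{system of potentials} over $\Bbbk$ consists of the following data. For each edge there is a finite tuple of variables $y_e$ and series $P_e,Q_e\in\Bbbk[[y_e]]$. For each vertex there is a finite tuple of variables $x_v$. For each half-edge $h$ at $v$ there is a tuple $f_h$ in the maximal ideal of $\Lambda_v[[x_v]]$, of the same length as $y_e$. Put $f_v=(f_h)_{h\text{ at }v}$ and
$$\Psi_v=\sum_{h\text{ at }v\text{, positive}}\big(P_e(y_e)+t_hQ_e(y_e)\big)\ -\sum_{h\text{ at }v\text{, negative}}P_e(y_e).$$
Let $\rr_v\subset\Lambda_v[[x_v]]$ be generated by the partial derivatives $\partial\Psi_v/\partial y$ evaluated at $f_v$. Let $c_h=t_h$ if $h$ is positive and $c_h=Q_e(f_h)$ if $h$ is negative. We require:
\begin{enumerate}
\item $\Psi_v(f_v)=0$ for each $v$.
\item At $t=\tau=0$, the map $(x_v)_v\mapsto(f_{h}-f_{h'})_e$ has invertible linear part. Here $h,h'$ are the positive and negative halves of $e$.
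\item For any three distinct half-edges at $v$ there is a product $\tau^I$ of distinct variables $\tau_\ell$ such that $\tau^Ic_{h_1}c_{h_2}c_{h_3}\in\rr_v$.
\end{enumerate}
\end{definition}

\begin{lemma} \label{char p} \sl
If $G$ has a system of potentials over a field of characteristic $p>0$, then its edges can be assigned to endpoints so that no vertex receives more than two.
\end{lemma}

\begin{proof}
Let $\Omega_e$ be the algebra of differential forms in the variables $y_e$, modulo the $p$th powers of these variables. The exterior derivative $d$ acts on it. Let $\int\co\Omega_e\to\Bbbk$ be the coefficient of the top form $\bigwedge_i y_{e,i}^{p-1}dy_{e,i}$. It vanishes on exact forms. All tensor products below obey the usual sign rule for graded spaces.

For a half-edge $h$ let $H_h$ be the cohomology of $\Omega_e$ with respect to the differential $\pm dP_e\wedge$, the sign being that of $h$. Three operators act on $H_h$: multiplication by $Q=Q_e$, the odd operator $\delta$ induced by $d$, and
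$$D=dQ\wedge\;=\delta Q-Q\delta.$$
On tensor products $\delta$ acts as a derivation. If $h,h'$ are the positive and negative halves of $e$, the integral of the wedge product defines $\kappa_e\co H_h\otimes H_{h'}\to\Bbbk$, and
$$\kappa_e\circ\delta=0,\qquad\kappa_e\circ(Q\otimes1)=\kappa_e\circ(1\otimes Q).$$

\emph{Step 1: a class for each vertex.} By condition (2), $f_v$ has injective linear part. So the kernel of the substitution $\Lambda_v[[y]]\to\Lambda_v[[x_v]]$ is generated by elements $\zeta_1,\ldots,\zeta_n$ of the maximal ideal which are part of a system of coordinates over $\Lambda_v$. Put
$$\Theta_v=\bigwedge_i\zeta_i^{p-1}d\zeta_i\ \in\ \Lambda_v\otimes\bigotimes_{h\text{ at }v}\Omega_e.$$
In this algebra $\zeta_i^p=0$, since the $p$th powers of all the variables vanish. Thus $\Theta_v$ is killed by $d$, by the $\zeta_i$ and by the $d\zeta_i$. Condition (1) says that $\Psi_v\in(\zeta)$, so $d\Psi_v\wedge\Theta_v=0$. Setting $t=\tau=0$ and using the K\"unneth formula, we obtain a class
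$$\theta_v\in\bigotimes_{h\text{ at }v}H_h,\qquad\delta\theta_v=0.$$

Let $\theta=\bigotimes_v\theta_v$ and $\kappa=\bigotimes_e\kappa_e$. Up to sign, $\kappa(\theta)$ is the integral of $\bigwedge_v\Theta_v|_{t=\tau=0}$, where the two copies of each $y_e$ are identified. By condition (2), after this identification the $\zeta_i$ of all the vertices together form a coordinate system in the variables $(y_e)_e$. The product of their $(p-1)$st powers therefore spans the socle of the truncated polynomial ring, and their Jacobian is a unit. Hence
\begin{equation} \label{nonzero}
\kappa(\theta)\neq0.
\end{equation}

\emph{Step 2: the relations.} Let $\pi_h$ be the projection $H_h\to H_h/DH_h$ if $h$ is positive, and multiplication by $Q$ if $h$ is negative. We claim that for distinct half-edges at $v$,
\begin{equation} \label{three}
(\pi_{h_1}\otimes\pi_{h_2}\otimes\pi_{h_3}\otimes1)\,\theta_v=0.
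\end{equation}
Regard the $c_h$ as functions of $t$ and $y$. Condition (3) gives a vector field $\xi$ in the variables $y$ with $\tau^Ic_{h_1}c_{h_2}c_{h_3}\equiv\iota_\xi d\Psi_v$ modulo $(\zeta)$. Since $d\Psi_v\wedge\Theta_v=0$,
$$\tau^Ic_{h_1}c_{h_2}c_{h_3}\Theta_v=d\Psi_v\wedge\iota_\xi\Theta_v.$$
Take the coefficient of $\tau^I$, noting that $\Psi_v$ does not involve $\tau$. Set $t_h=0$ unless $h$ is one of the three half-edges. Let $t^+$ be the product of the $t_h$ over the positive ones among the three. Let $\Theta'$ be $\Theta_v|_{t=\tau=0}$ multiplied by the $Q_e$ of the negative ones. We find that $t^+\Theta'$ is exact for $d\Psi_v\wedge$.

For each positive $h$ among the three take a homogeneous functional $\lambda_h$ on $H_h/DH_h$, and represent it by a functional on $\Omega_e$. Then $\lambda_h(dQ_e\wedge\cdot)$ vanishes on the kernel of $dP_e\wedge$, so it equals $-\lambda'_h(dP_e\wedge\cdot)$ for some functional $\lambda_h'$. This means that $\lambda_h+t_h\lambda'_h$ vanishes on the image of $d(P_e+t_hQ_e)\wedge$. Apply these chain maps to the corresponding factors of $t^+\Theta'$. The result, $t^+(\bigotimes\lambda_h\otimes1)\Theta'$, is exact for the differential on the remaining factors, which does not involve $t$. Taking the coefficient of $t^+$ proves (\ref{three}).

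\emph{Step 3: splitting each edge.} Let $h$ be the positive half of $e$. Choose an operator $\sigma$ of degree $-1$ on $H_h$ with $D\sigma D=D$. Then
$$1-\big(\delta(Q\sigma)+(Q\sigma)\delta\big)=(1-D\sigma)-Q(\delta\sigma+\sigma\delta).$$
The left side is chain homotopic to the identity with respect to $\delta$. Therefore $\kappa_e$ differs by a $\delta$-coboundary from $\kappa_e^++\kappa_e^-$, where
$$\kappa_e^+=\kappa_e\circ\big((1-D\sigma)\otimes1\big),\qquad\kappa_e^-=-\kappa_e\circ\big((\delta\sigma+\sigma\delta)\otimes Q\big).$$
Since $(1-D\sigma)D=0$, the functional $\kappa_e^+$ factors through $\pi_h\otimes 1$. The functional $\kappa_e^-$ factors through $1\otimes\pi_{h'}$.

Tensor products of cohomologous cocycles are cohomologous, and $\delta\theta=0$. So
$$\kappa(\theta)=\Big(\bigotimes_e(\kappa_e^++\kappa_e^-)\Big)(\theta).$$
The terms in the expansion of the right side correspond to assignments of the edges to endpoints. By (\ref{three}), a term vanishes if some vertex receives three or more edges. By (\ref{nonzero}), some term does not vanish.
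\end{proof}

\section{Proof of theorem \ref{count}} \label{count section}

Given an admissible cut, we construct a system of potentials over $\C$ and then reduce it modulo a prime.

\subsection{Homology of the cut} \label{homology}
Let $\Sigma_v\subset K_v$ be the union of the arcs from $o_v$ to the points $o_e$ and of the auxiliary loops. The union of the $\Sigma_v$ is a spine of $X(G)$. By the Mayer--Vietoris sequence, the difference of restrictions is an isomorphism
\begin{equation} \label{MV}
\bigoplus_vH^i(W_v,\Sigma_v)\longrightarrow\bigoplus_eH^i(Y_e,o_e)
\end{equation}
for every $i$. The auxiliary loops are independent in $H_1(X(G))$, hence in $H_1(W_v)$. So $H^2(W_v,\Sigma_v)=H^2(W_v)$, and $H^1(W_v,\Sigma_v)$ consists of the classes in $H^1(W_v)$ that vanish on the auxiliary loops. We draw three conclusions.

(a) The restriction $H^2(W_v)\to\bigoplus_{h\text{ at }v}H^2(Y_e)$ is injective.

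(b) If $h,h'$ are the halves of $e$, exactly one of $z_h,z_{h'}$ is nonzero in $H_1(Y_e)$. Indeed, the image of $H^1(Y_e)$ in $H^1(T_e)$ is a line. By (\ref{MV}) it is spanned by the restriction of a class from one of the two adjacent pieces, and such a class vanishes on one of the two curves.

Call $h$ \emph{positive} and $h'$ \emph{negative} if $z_h\neq0$ in $H_1(Y_e)$. Orient $Y_e$ as a part of the boundary of the piece on the positive side. Put $\alpha_e=z_h$ and $\beta_e=z_{h'}^{\pm1}$, with the sign required in section \ref{edge section}. Then $\beta_e$ is null-homotopic in the $K_v$ on the positive side, and $\alpha_e$ in the $K_v$ on the negative side.

(c) The image of $(\xi_v)_v$ under (\ref{MV}) takes the value $\xi_v(\alpha_e)$ on $\alpha_e$, where $v$ is the positive end of $e$. These values can be prescribed arbitrarily. So the auxiliary loops at $v$, together with the $\alpha_e$ that are positive at $v$, are independent in $H_1(W_v)$. Moreover, (\ref{MV}) restricts in degree one to an isomorphism between the subspaces on which all the $\alpha_e$ vanish.

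\subsection{The identities at a vertex}
Apply section \ref{edge section} to each $Y_e$, obtaining $J_e$, $A_e$, $b_e$ and a potential which we denote by $\mathcal P_e(a,y_e)$. Fix a vertex $v$. By (c) we may write
$$R(W_v)=\C[[a_h,\nu_\ell,x_v]]/\rr,\qquad\rr\subset\m^2,$$
where $a_h=\log\rho(\alpha_e)$ for the positive $h$ at $v$, $\nu_\ell=\log\rho(\ell)$ for the auxiliary loops, and $x_v$ are the variables of the remaining basis loops. Put $a_h=0$ for negative $h$.

The restriction of $\rho$ to $Y_e$ is given by a substitution $(a,y_e)\mapsto(a_h,f_h)$, where we lift $f_h$ to the power series ring. This substitution takes $J_e$ into $\rr$. Write $\pm$ for the sign of $h$. We claim that
\begin{equation} \label{vertex identities}
\sum_{h\text{ at }v}\pm\mathcal P_e(a_h,f_h)\in\rr^2,\qquad
\rr=\Big(\frac{\partial\mathcal P_e}{\partial y_e}(a_h,f_h)\ :\ h\text{ at }v\Big).
\end{equation}

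Define a connection on $\partial W_v$ as follows. On $Y_e$ it is $A_e(a_h,f_h)$. Near $T_e$ this equals $a_h\,ds+b_h\,dr$, where $b_h=b_e(a_h,f_h)$. On $O_h$ choose a closed form $\vartheta$ that vanishes near the puncture, has integral zero along the base arc, and equals $ds$ near $T_e$ if $h$ is positive and $dr$ if $h$ is negative. For negative $h$ use the connection $b_h\vartheta$. For positive $h$ use $a_h\vartheta+b_h\chi\,dr$, where $\chi$ is a cutoff function in a collar of $T_e$. In this case $b_h$ has entries in $\rr$, because $\beta_e$ is trivial in $\pi_1K_v$. On the handle of an auxiliary loop use $\nu_\ell$ times a closed form dual to $\ell$. Extend by zero over the rest of $K_v$.

Modulo $\rr$ this connection is flat. Its holonomy agrees with $\rho$ on $\pi_1K_v$ and on each $\pi_1Y_e$, and these groups generate $\pi_1\partial W_v$. So it extends to a universal connection $A$ on $W_v$.

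The Chern--Simons form vanishes on $K_v$ outside the positive $O_h$. A positive $O_h$ contributes
$$\tfrac12\tr(a_hb_h)\int_{O_h}\vartheta\wedge d(\chi\,dr)=\tfrac12\tr(a_hb_h),$$
by Stokes' theorem and since $O_h$ and $Y_e$ induce opposite orientations on $T_e$. Thus the sum in (\ref{vertex identities}) equals $\CS(A|_{\partial W_v})$. It lies in $\rr^2$ by (\ref{variation}).

By proposition \ref{edge}(1), the second ideal in (\ref{vertex identities}) is generated by the images of the $J_e$. If a functional $\lambda$ on $\rr/\m\rr$ kills this ideal, then $\lambda(F)$ vanishes on each $Y_e$. It is then exact by (a), and $\lambda=0$ by lemma \ref{curvature}. Nakayama's lemma completes the proof of (\ref{vertex identities}).

Finally, at $a=\nu=0$ the linear part of $(x_v)_v\mapsto(f_h-f_{h'})_e$ is the isomorphism in (c), tensored with $\g$. So condition (2) of definition \ref{system} holds.

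\subsection{Evaluating the test words} \label{evaluate}
Put $u_+=E_{21}$, $u_-=E_{12}$ and $u_0=E_{11}-E_{22}$. Specialize the variables by
$$a_h=t_hE_{12}\quad(h\text{ positive}),\qquad\nu_\ell=\tau_\ell\,u(\ell),$$
where
$$u(\ell^{\,\epsilon}_{j,1})=u(\ell^{\,\epsilon}_{j,2})=u_\epsilon,\qquad u(\ell^{\,\epsilon}_{1,3})=u(\ell^{\,\epsilon}_{2,3})=u_{-\epsilon},\qquad u(\ell^{\,\epsilon}_{3,3})=u_0.$$
We continue to write $\rr$ and $f_h$ for their images in $\Lambda_v[[x_v]]$. The identities (\ref{vertex identities}) persist, and $\rho(\ell)=1+\tau_\ell\,u(\ell)$.

For a matrix $z\equiv1$ modulo $\m$ write $z^+=z_{12}$ and $z^-=z_{21}$. Direct calculation gives the Lie brackets
\begin{align*}
[zu_+z^{-1},u_+]&=z^+(\det z)^{-1}(-2z_{22}\,u_+-z_{12}\,u_0),\\
[zu_-z^{-1},u_-]&=z^-(\det z)^{-1}(-2z_{11}\,u_-+z_{21}\,u_0).
\end{align*}
If $\tau^2=\tau'^2=0$, the group commutator of $z$ with $1+\tau u$ is $1+\tau(zuz^{-1}-u)$, and that of $1+\tau u$ with $1+\tau'u'$ is $1+\tau\tau'[u,u']$.

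Take three distinct half-edges at $v$, and consider the test word (\ref{test word}) in which $\epsilon_j$ is the sign of $h_j$. By these formulas,
$$\rho(\hat z_j)=1+\tau^{(j)}\,\rho(z_{h_j})^{\epsilon_j}\,\Xi_j.$$
Here $\tau^{(j)}$ is the product of the three variables belonging to $\hat z_j$, and $\rho(z_{h_j})^{\epsilon_j}$ is the matrix entry just defined. Modulo $\m$, the matrices $\Xi_1,\Xi_2,\Xi_3$ are nonzero multiples of $u_0,u_0,u_{\epsilon_3}$.

The ideal generated by the three $\tau^{(j)}$ has vanishing fourth power, so the $\rho(\hat z_j)$ generate a nilpotent group of class at most three. The test word is therefore sent to
$$1\pm\prod_j\big(\tau^{(j)}\rho(z_{h_j})^{\epsilon_j}\big)\cdot[\Xi_1,[\Xi_2,\Xi_3]].$$
Since $[u_0,[u_0,u_\epsilon]]=4u_\epsilon$, some entry of the bracket is a unit. The cut is admissible, so the scalar product vanishes modulo $\rr$. For positive $h$ we have $\rho(z_h)^+=t_h$. For negative $h$, $\rho(z_h)^-$ is a unit multiple of $\rho(\beta_e)_{21}$, which equals $Q_{Y_e}(f_h)$ modulo $\rr$. This is the relation in condition (3).

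\subsection{Reduction modulo a prime}
Let $P_e,Q_e,U_e$ be the series of proposition \ref{edge}(2) for $Y_e$. Replace each $f_h$ by $y'(f_h)$, with $t=t_h$ for positive $h$ and $t=0$ for negative $h$. A change of variables preserves gradient ideals. Condition (2) is unaffected since $J_0\subset\m^2$, and a negative $f_h$ does not change modulo $\rr$. Now (\ref{vertex identities}) holds for the function $\Psi_v+\sum t_hU_e$, the sum being over positive $h$ at $v$.

For positive $h$ we have $\rho(\beta_e)=1$, so substitution of $f_h$ takes the ideal $\mathfrak b$ into $\rr+(t_h)$. As $U_e\in\mathfrak b^2$ and $t_h^2=0$, it follows that $t_hU_e(f_h)\in\rr^2$ and that the derivatives of $t_hU_e$ at $f_h$ lie in $\m\rr$. Therefore
$$\Psi_v(f_v)\in\rr^2,\qquad\rr_v=\rr.$$
The second derivatives of $\Psi_v$ at $f_v$ lie in $\m$, because $P_e\in\m^3$. By lemma \ref{correction} we may change $f_v$ modulo $\rr$ so that $\Psi_v(f_v)=0$, still with $\rr_v=\rr$. This preserves condition (3). It preserves (2) because $\rr\subset\m^2$ at $t=\tau=0$. We now have a system of potentials over $\C$ in which all $P_e,Q_e$ are algebraic.

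Take as unknowns the $f_h$ and the coefficients expressing the memberships in (3). Expand them in the monomial basis of $\Lambda_v$. By Taylor's formula, (1) and (3) become a finite system of algebraic equations for series in $x_v$. Artin's theorem gives an algebraic solution with the same constant and linear terms, so (2) still holds. By Eisenstein's theorem, the coefficients of all the series involved, together with the inverse of the determinant in (2), lie in a finitely generated subring of $\C$. The quotient of this ring by a maximal ideal is a finite field, and reducing the coefficients gives a system of potentials over it. Lemma \ref{char p} completes the proof of theorem \ref{count}. \qed

\section{Proof of theorem \ref{main}} \label{proof section}

Let $\Gamma$ be nonamenable. By Kesten's theorem \cite{Ke}, it has a finitely supported symmetric probability measure whose convolution operator on $\ell^2(\Gamma)$ has norm less than one. A convolution power $\mu$ of this measure has norm at most $1/120$. Hence
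\begin{equation} \label{Kesten}
\mu^{*k}(g)\leq120^{-k}\qquad\text{for all }g\in\Gamma,\ k\geq1.
\end{equation}
Let $S$ be the support of $\mu$. Equation (\ref{Kesten}) is the only consequence of nonamenability that we use.

\subsection{Labeled graphs}
A \emph{labeling} of a graph is an orientation of its edges together with an element $c(e)\in S$ for each edge. For an edge path $w$, let $c(w)\in\Gamma$ be the product of the labels along it, inverted on edges that are traversed backwards. A path is \emph{reduced} if it does not backtrack.

\begin{lemma} \label{random} \sl
For every finite set $B\subset\Gamma$ there are an integer $M\geq1$ and a finite connected labeled graph $G$ of girth greater than $4M$, with $|E(G)|>2|V(G)|$, such that every reduced path $w$ satisfies:
\begin{enumerate}
\item if $1\leq|w|\leq2M$ then $c(w)\neq1$;
\item if $M<|w|\leq2M$ then $c(w)\notin B$.
\end{enumerate}
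\end{lemma}

\begin{proof}
Choose $M$ with $20^M>2|B|$. The free group of rank three is residually finite, so one of its finite quotients has a $6$-regular Cayley graph of girth greater than $4M$. Say it has $n$ vertices and $3n$ edges. Label the edges independently, with distribution $\mu$.

A reduced path of length $k\leq2M$ has distinct edges, and $\mu$ is symmetric, so $c(w)$ has distribution $\mu^{*k}$. Call a vertex \emph{bad} if some reduced path starting there violates (1) or (2). At most $6^k$ paths of length $k$ start at a given vertex. By (\ref{Kesten}), the vertex is bad with probability at most
$$\sum_{k\geq1}20^{-k}+|B|\sum_{k>M}20^{-k}=\frac{1+|B|\,20^{-M}}{19}<\frac1{10}.$$
So for some labeling fewer than $n/10$ vertices are bad. Deleting them leaves more than $3n-6n/10>2n$ edges. Some component $G$ of the remaining graph has $|E(G)|>2|V(G)|$.
\end{proof}

\subsection{Disks over the Cayley graph}
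Suppose that $\Gamma$ is good. Let $\cR$ be the rose with an oriented petal for each $s\in S$. Let $\phi\co\pi_1X(\cR)\to\Gamma$ send the petal $s$ to $s$ and the auxiliary loops to $1$. Lemma \ref{disks} provides disjoint disks $\Delta_r$, one for each test word $r$ of $\cR$.

Whenever a graph is immersed in $\cR$, we build its handlebody from copies of the handles of $X(\cR)$. The handlebody is then immersed in $X(\cR)$, compatibly with the tori $T_e$ and the loops $z_h$, $\ell$.

The $\Gamma$-cover of $X(\cR)$ is the handlebody of the Cayley graph, which has an edge from $g$ to $gs$ for every $g\in\Gamma$ and $s\in S$. Let $\widetilde\Delta_r$ be the lift of $\Delta_r$ whose boundary lies in the piece at the vertex $1$. The double point loops of $\Delta_r$ lie in $\ker\phi$, so
\begin{equation} \label{translates}
g\widetilde\Delta_r\cap\widetilde\Delta_{r'}=\emptyset\quad\text{unless }g=1\text{ and }r=r'.
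\end{equation}
Choose a finite connected subgraph $\cC$ of the Cayley graph that contains all the edges at $1$, and such that $X(\cC)$ contains all the $\widetilde\Delta_r$. Apply lemma \ref{random} to the finite set
$$B=\{g\in\Gamma: g\,\cC\cap\cC\neq\emptyset\},$$
obtaining $M$ and $G$. Note the order of the choices: $S$ is fixed before the disks, while $M$ and $G$ are chosen after them. The labeling defines a map $G\to\cR$. It is an immersion, by condition (1) for paths of length two.

\subsection{Transplanting the disks}
We place a copy of $\cC$ at every vertex of $G$, and glue the copies as the labeling dictates. On $V(G)\times\cC$ declare $(v,x)\sim(v',x')$ if there is a reduced path $w$ from $v$ to $v'$, possibly constant, with
$$|w|\leq M\qquad\text{and}\qquad x=c(w)\,x'.$$
This relation is reflexive and symmetric. To see that it is transitive, suppose that $w'$ relates $(v',x')$ to $(v'',x'')$. The reduction $w''$ of $ww'$ has length at most $2M$, and $x=c(w'')x''$, so $c(w'')\in B$. By condition (2), $|w''|\leq M$.

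The quotient is a finite graph $\cN$ immersed in $\cR$. The only reduced closed path of length at most $M$ in $G$ is constant, so each $\{v\}\times\cC$ embeds in $\cN$. Call its image $\cC_v$. The graph $G$ also embeds in $\cN$. A vertex $v$ goes to the class of $(v,1)$, and an edge from $v$ to $v'$ with label $s$ goes to the edge of $\cC_v$ from $(v,1)$ to $(v,s)\sim(v',1)$. Distinct vertices have distinct images by condition (1).

\begin{lemma} \label{retraction} \sl
There is a retraction $u\co\cN\to G$ which is null-homotopic on each $\cC_v$.
\end{lemma}

\begin{proof}
For each vertex $n$ of $\cN$ choose $u(n)\in V(G)$ with $n\in\cC_{u(n)}$, taking $u(n)=n$ if $n\in G$. Let $G_v$ be the union of the reduced paths of length at most $M$ starting at $v$. It is a tree. If $n\in\cC_v$ then $u(n)\in G_v$, by the definition of the equivalence relation.

An edge of $\cN$ with endpoints $n,n'$ lies in some $\cC_v$. Send it to the path from $u(n)$ to $u(n')$ in $G_v$. Since the girth exceeds $4M$, this is the only reduced path of length at most $2M$ in $G$ between these vertices. So it does not depend on the choice of $v$. Thus $u(\cC_v)\subset G_v$ for every $v$, and $u$ is the identity on $G$.
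\end{proof}

A test word at a vertex $v$ of $G$ projects to a test word $r$ of $\cR$. Let $\Delta_{v,r}$ be the copy of $\widetilde\Delta_r$ in $X(\cC_v)\subset X(\cN)$. By the last statement of lemma \ref{disks}, its boundary $\gamma_{v,r}$ lies in the piece $K_v$ of $\partial X(G)$ and represents the given test word there.

These disks are pairwise disjoint. Indeed, suppose that $\Delta_{v,r}$ meets $\Delta_{v',r'}$. The intersection point lies in a handle common to $X(\cC_v)$ and $X(\cC_{v'})$. So $\widetilde\Delta_r$ meets $c(w)\widetilde\Delta_{r'}$ for some reduced path $w$ from $v$ to $v'$ with $|w|\leq M$. By (\ref{translates}), $r=r'$ and $c(w)=1$. By condition (1), $w$ is constant and $v=v'$.

It remains to move the disks from $X(\cN)$ into $X(G)$. Attach an external collar to $X(G)$, obtaining a larger copy $X'$ of it. Extend the curves $\gamma_{v,r}$ across the collar by product annuli. The manifold $X(\cN)$ is obtained from $X(G)$ by attaching $0$- and $1$-handles away from these curves. Embed the new handles in the interior of the collar, preserving orientation. Place the $0$-handle of $n$ over $K_{u(n)}$. Let the handle of an edge follow a path in the boundary that projects to the image of that edge under $u$, and let the new auxiliary handles follow trivial loops. The handles are thin neighborhoods of points and arcs in a $4$-manifold, so by general position they miss one another and the annuli.

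This embeds $X(\cN)$ in $X'$, and the composition with $q\co X'\to G$ is homotopic to $X(\cN)\to\cN\xrightarrow{u}G$. By lemma \ref{retraction}, each $X(\cC_v)$ is null in $X'$. So is each $\Delta_{v,r}$ together with its annulus.

All test words of $G$ therefore bound pairwise disjoint null disks in $X'\cong X(G)$. Lemma \ref{null implies cut} gives an admissible cut, and theorem \ref{count} gives $|E(G)|\leq2|V(G)|$. This contradicts the choice of $G$, so $\Gamma$ is not good. \qed

\end{document}
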